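\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Gram intervals with exactly one zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a real function a ``reverse'' with the following property:
between consecutive points of a grid, either the reverse vanishes or the
function has exactly one zero. Applied to Hardy's function, this shows that
a positive proportion of the intervals between consecutive Gram points contain
exactly one zero of $\zeta(\frac12+it)$. Thus Gram's law holds a positive
proportion of the time. It was not previously known to hold infinitely often.
The result is unconditional.
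\end{abstract}

\maketitle

\section{Introduction}

Hardy's function is
\begin{equation}
Z(t)=e^{i\vartheta(t)}\zeta(\tfrac12+it),
\qquad
\vartheta(t)=\arg\Gamma(\tfrac14+\tfrac{it}{2})-\tfrac t2\log\pi .
\end{equation}
It is real for real $t$. The \emph{Gram point} $g_n\ge 7$ is defined by
$\vartheta(g_n)=n\pi$, and \emph{Gram's law} is said to hold for the
\emph{Gram interval} $[g_n,g_{n+1})$ if that interval contains exactly one
zero of $Z$; see \cite[Definition~2]{HH}.

Our main result is the following.

\begin{theorem}\label{thm:gram}
There is a constant $c>0$ such that, for all large $T$, at least $cT\log T$
of the Gram intervals in $[T,2T]$ contain exactly one zero of $Z$, counted
with multiplicity.
\end{theorem}

The number of Gram intervals in $[T,2T]$ is asymptotic to
$\frac{1}{2\pi}T\log T$, so the law holds for a positive proportion of them.

The difficulty lies in the word ``exactly,'' as a comparison with earlier
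work shows. The pattern was noticed by Gram~\cite{G} in 1903 and named by
Hutchinson~\cite{Hu}, who found the first exceptions. Titchmarsh proved that
infinitely many Gram intervals contain an odd number of zeros~\cite{T1}, and
that the law fails infinitely often~\cite{T2}. Selberg~\cite{S} announced that
a positive proportion of the intervals contain a zero and that a positive
proportion contain none; see \cite{F,K,Tr2} for proofs and refinements.
Random matrix theory predicts that the law holds for about $66\%$ of the
intervals~\cite{F,HH}. But whether it holds infinitely often has remained
open~\cite{K,Tr1,Tr2}, and we do not know of an earlier proof even under the
Riemann hypothesis.

There are two obstacles. A sign change of $Z$ does not distinguish one zero
from three. And, as Trudgian~\cite{Tr1} points out, the known moments of the
argument of $\zeta$ do not distinguish the counts $1,1,1,1,\ldots$ from
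$0,2,0,2,\ldots$. It is now known that more than two thirds of the zeros are
simple and on the critical line~\cite{AF,La1}, and that most zeros are isolated
on the scale of the mean spacing~\cite{La2}. Those statements are also
compatible with the counts $0,2,0,2,\ldots$.

We prove a more precise result, in which the grid may be shifted. For
$0\le\varphi<\pi$ define $g_n(\varphi)$ by
$\vartheta(g_n(\varphi))=n\pi+\varphi$, and let $G_n(\varphi)$ be the segment
of the critical line from $\frac12+ig_n(\varphi)$ to
$\frac12+ig_{n+1}(\varphi)$.

\begin{theorem}\label{thm:shift}
There are constants $c>0$ and $T_0$ such that, for every $T\ge T_0$ and every
$\varphi$, at least $cT\log T$ of the segments $G_n(\varphi)$ between heights
$T$ and $2T$ have the following property. Counted with multiplicity,
$\zeta(s)$ has exactly one zero within distance $c/\log T$ of the segment.
That zero lies on the segment, at distance at least $c/\log T$ from both ends.
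\end{theorem}

Theorem~\ref{thm:gram} follows on taking $\varphi=0$.

One step of the proof resembles an idea of Conrey, Farmer and Imamo\u{g}lu~\cite{CFI}.
On a suitable grid, a cosine polynomial and the polynomial with reversed
coefficients agree up to an alternating sign. So in each cell of the grid one
of the two must vanish, and this deterministic fact can then be averaged. The
Gram points form a grid of the same kind, because
$Z(g_n)=(-1)^n\zeta(\frac12+ig_n)$. We borrow the name ``reverse'' for an
auxiliary function, defined so that in each cell either the reverse
vanishes or the original function has \emph{exactly} one zero.

Section~\ref{sec:reverse} contains this argument and deduces
Theorem~\ref{thm:shift} from two mean value estimates, which are proved in
Section~\ref{sec:moments}. Section~\ref{sec:other} concerns stricter forms of
Gram's law.

\section{Hardy's function and its reverse}\label{sec:reverse}

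Let $I=[-\frac\pi2,\frac\pi2]$, with the probability measure
$d\nu(x)=\frac12\cos x\,dx$. The \emph{reverse} of $f\in C^2(I)$ is
\begin{equation}
f^*(x)=f(x)\sin x+f'(x)\cos x .
\end{equation}
Thus $f^*(\pm\frac\pi2)=\pm f(\pm\frac\pi2)$. The reverse of $\sin\xi x$ is
\[
\tfrac{1+\xi}{2}\cos((1-\xi)x)-\tfrac{1-\xi}{2}\cos((1+\xi)x),
\]
so the frequency $\xi$ is replaced by $1-\xi$, as in \cite{CFI}, together with
its alias $1+\xi$. Put
\begin{align}
\Delta_x f&=f(x)+f''(x)-f(0)-f''(0),\\
Q(f)&=-f(-\tfrac\pi2)f(\tfrac\pi2)-\int_I(\Delta_xf)^2\,d\nu(x).
\end{align}

\begin{proposition}\label{prop:main}
Let $f\in C^2(I)$ be real valued.
\begin{enumerate}
\item[(a)] If $f^*$ has no zero in $I$, then $f$ has exactly one zero in $I$.
That zero is simple and is not an endpoint.
\item[(b)] If $Q(f)>0$, then $f^*$ has no zero in $I$.
\end{enumerate}
\end{proposition}

Part~(a) resembles the alternative in \cite[Proposition~2.1]{CFI}.
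Part~(b) lets us test it with a quadratic form, whose average can be computed.
Combining an inequality from calculus with moments of $Z$ and its derivatives
is in the spirit of Hall's work on large gaps between zeros~\cite{Ha}.

We average with a mollifier as a weight, following Selberg and
Levinson~\cite{S,Le}. From now on $T$ is large, $L=\log T$, $y=T^{1/10}$, and
\begin{equation}
M(s)=\sum_{k\le y}\frac{\lambda(k)}{k^s},
\qquad
\lambda(k)=\mu(k)\Bigl(\frac{\log(y/k)}{\log y}\Bigr)^3,
\end{equation}
with $\lambda(k)=0$ for $k>y$. Define $t_n$ by
$\vartheta(t_n)=(n+\frac12)\pi+\varphi$, and let $s_n=\frac12+it_n$.
The functions $\vartheta$ and $Z$ are holomorphic for $\Re t>0$, so we may set
\begin{equation}
F_n(z)=Z(t_n+2z/L),\qquad \|F_n\|=\max_{|z|\le3}|F_n(z)|.
\end{equation}
Fix a smooth function $0\le\Phi\le1$, supported in $[\frac54,\frac74]$ and not
identically zero, and put
\begin{equation}
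W_n=\Phi(t_n/T)\,|M(s_n)|^2,\qquad N=\frac{TL}{2\pi}\int\Phi(x)\,dx .
\end{equation}
All implied constants are independent of $\varphi$.

\begin{proposition}\label{prop:moments}
We have
\begin{equation}\label{eqn:fourth}
\sum_n W_n^2\,\|F_n\|^4\ll N
\end{equation}
and, uniformly for complex $u,v$ with $|u|,|v|\le3$,
\begin{equation}\label{eqn:second}
\sum_n W_nF_n(u)F_n(v)=N K(u,v)+O(T),
\end{equation}
where
\begin{equation}
K(u,v)=\cos(u-v)+\Bigl(18+\frac{2uv}{35}\Bigr)\frac{\sin(u-v)}{u-v}.
\end{equation}
\end{proposition}

Only $O(N)$ of the $W_n$ are nonzero, so \eqref{eqn:fourth} and the
Cauchy--Schwarz inequality give
\begin{equation}\label{eqn:sup}
\sum_n W_n\|F_n\|^2\ll N .
\end{equation}

The shape of $K$ explains why the method works. The function
$\frac{\sin x}{x}=\int_0^1\cos\xi x\,d\xi$ has a palindromic spectrum,
unchanged by $\xi\mapsto1-\xi$, and so it favors neither $f$ nor $f^*$. The
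term $\cos(u-v)$ breaks the tie. It raises the average of
$-f(-\frac\pi2)f(\frac\pi2)$, and it is annihilated by $\Delta_x$.

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
Since $K(-\frac\pi2,\frac\pi2)=-1$,
\begin{equation}\label{eqn:ends}
-\sum_nW_nF_n(-\tfrac\pi2)F_n(\tfrac\pi2)=N+O(T).
\end{equation}
Let $e_\xi(z)=e^{i\xi z}$ and $\tilde e_\xi(z)=ze^{i\xi z}$. Then
\[
K(u,v)=\cos(u-v)+\frac12\int_{-1}^1
\Bigl(18\,e_\xi(u)e_{-\xi}(v)+\frac2{35}\,\tilde e_\xi(u)\tilde e_{-\xi}(v)\Bigr)d\xi .
\]
For $x\in I$ and $-1\le\xi\le1$ we have
\begin{align*}
|\Delta_xe_\xi|&=(1-\xi^2)\,|e^{i\xi x}-1|\le(1-\xi^2)\,|\xi x|,\\
|\Delta_x\tilde e_\xi|&=|(1-\xi^2)xe^{i\xi x}+2i\xi(e^{i\xi x}-1)|
\le(1+\xi^2)|x|\le2|x| .
\end{align*}
By Cauchy's estimates we may apply $\Delta_x$ to \eqref{eqn:second} in each
variable. Using $\int_0^1\xi^2(1-\xi^2)^2\,d\xi=\frac8{105}$, we obtain
\[
\sum_nW_n(\Delta_xF_n)^2
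\le\Bigl(18\cdot\frac8{105}+\frac2{35}\cdot4\Bigr)x^2N+O(T)
=\frac85\,x^2N+O(T),
\]
uniformly for $x\in I$. Now $\int_Ix^2\,d\nu=\frac{\pi^2}4-2<\frac12$, so
together with \eqref{eqn:ends} this gives
\begin{equation}\label{eqn:Qmean}
\sum_nW_nQ(F_n)\ge\frac N5-O(T).
\end{equation}

By \eqref{eqn:sup} and \eqref{eqn:Qmean} there is a constant $\delta>0$ such
that, for large $T$,
\[
\sum_nW_n\bigl(Q(F_n)-\delta\|F_n\|^2\bigr)\ge\frac N{10}.
\]
Let $\mathcal G$ be the set of $n$ for which the summand is positive. Since
$Q(F_n)\le\|F_n\|^2$, the bound \eqref{eqn:fourth} gives
\[
\frac N{10}\le\sum_{n\in\mathcal G}W_n\|F_n\|^2\ll|\mathcal G|^{1/2}N^{1/2}.
\]
Hence $|\mathcal G|\gg TL$.

For $n\in\mathcal G$, the function $F_n/\|F_n\|$ belongs to the family
$\mathcal F$ of functions $f$ which are holomorphic and bounded by $1$ in
$|z|<3$, are real on the real axis, and satisfy $Q(f)\ge\delta$. By
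Proposition~\ref{prop:main}, each $f\in\mathcal F$ has exactly one zero in $I$,
which is simple and interior. We claim that for some $\epsilon>0$, depending
only on $\delta$, this zero is at distance at least $\epsilon$ from the ends of
$I$, and $f$ has no other complex zero within $\epsilon$ of $I$. Indeed,
$\mathcal F$ is compact under locally uniform convergence, by Montel's theorem.
If the claim failed, Hurwitz's theorem would give a member of $\mathcal F$
which vanishes at an end of $I$, or has two zeros in $I$ counted with
multiplicity.

Finally, $\vartheta'(t)=\frac L2+O(1)$ on $[T,2T]$. So under $t=t_n+2z/L$ the
points $g_n(\varphi)$ and $g_{n+1}(\varphi)$ correspond to
$z=\mp\frac\pi2+O(1/L)$. Therefore every $n\in\mathcal G$ has the required
property, provided $c\le\epsilon$ and $T$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}
The two parts come from the two identities
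\begin{equation}\label{eqn:identities}
\Bigl(\frac{f(x)}{\cos x}\Bigr)'=\frac{f^*(x)}{\cos^2x},
\qquad
(f^*)'(x)=\bigl(f(x)+f''(x)\bigr)\cos x .
\end{equation}

For (a), we may suppose $f^*>0$ on $I$. The values at the ends give
$f(-\frac\pi2)<0<f(\frac\pi2)$, so $f$ has an interior zero. By the first
identity $f(x)/\cos x$ has positive derivative in the interior, so that zero
is unique and simple.

For (b), suppose that $Q(f)>0$ and $f^*(x_0)=0$. Since
\[
f^*(-\tfrac\pi2)f^*(\tfrac\pi2)=-f(-\tfrac\pi2)f(\tfrac\pi2)>0,
\]
the point $x_0$ is interior. Let $p$ and $q=1-p$ be the $\nu$-measures of
$[-\frac\pi2,x_0]$ and $[x_0,\frac\pi2]$, and let $m_1$ and $m_2$ be the
$\nu$-averages of $f+f''$ on these two intervals. The second identity gives
$f^*(-\frac\pi2)=-2pm_1$ and $f^*(\frac\pi2)=2qm_2$. Hence, with
$m=f(0)+f''(0)$,
\begin{align*}
-f(-\tfrac\pi2)f(\tfrac\pi2)=-4pq\,m_1m_2
&\le pq(m_1-m_2)^2\\
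&\le p(m_1-m)^2+q(m_2-m)^2\\
&\le\int_I(f+f''-m)^2\,d\nu .
\end{align*}
The two sides of the middle inequality differ by $(pm_1+qm_2-m)^2$, and the
last inequality is Cauchy--Schwarz on each interval. So $Q(f)\le0$, a
contradiction.\qed

\section{Mollified moments}\label{sec:moments}

We deduce Proposition~\ref{prop:moments} from known formulas for the
corresponding integrals. Two standard facts are used in both parts.

First, Mellin inversion gives, for all $k\ge1$,
\begin{equation}\label{eqn:mellin}
\lambda(k)=\mu(k)\int k^{-z}\,d\kappa(z),
\qquad
d\kappa(z)=\frac{6\,y^z}{(\log y)^3}\,\frac{dz}{2\pi i\,z^4},
\end{equation}
where the integral is over the line $\Re z=50/L$. On that line $|y^z|=e^5$, so
\begin{equation}\label{eqn:kappa}
\int|d\kappa(z)|\ll1,\qquad \int|z|^2\,|d\kappa(z)|\ll L^{-2}.
\end{equation}

Second, let $A$ and $B$ be fixed, let $a_1,\dots,a_A,b_1,\dots,b_B$ have real
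part at least $1/L$, and suppose that for every prime $p$
\[
E_p=1+\sum_{i=1}^Ap^{-1-a_i}-\sum_{j=1}^Bp^{-1-b_j}+O(p^{-3/2}).
\]
Comparison of Euler products gives
\begin{equation}\label{eqn:euler}
\Bigl|\prod_pE_p\Bigr|\ll
\frac{\prod_i|\zeta(1+a_i)|}{\prod_j|\zeta(1+b_j)|}
\ll L^A\prod_{j=1}^B|b_j| .
\end{equation}
Here we used $1/\zeta(1+b)\ll|b|$ for $\Re b\ge0$. This follows from the pole
of $\zeta$ and the bound $1/\zeta(\sigma+it)\ll\log^7(|t|+2)$ for $\sigma\ge1$
\cite[\S3.6]{T3}.

\subsection{Proof of \eqref{eqn:fourth}}
Fix a smooth $\Psi\ge0$, supported in $[1,2]$ and equal to $1$ on
$[\frac98,\frac{15}8]$. For real $\eta$ with $|\eta|\le1/L$ write
$M(s+\eta)^2=\sum r(h)h^{-s}$. The $r(h)$ are real, are $O(h^\varepsilon)$, and
vanish for $h>T^{1/5}$. For $\alpha=(\alpha_1,\dots,\alpha_4)$ with
$\alpha_j\ll1/L$, let
\[
J(\alpha)=\int
\prod_{j=1}^2\zeta(\tfrac12+it+\alpha_j)\prod_{j=3}^4\zeta(\tfrac12-it+\alpha_j)\,
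|M(\tfrac12+\eta+it)|^4\,\Psi\Bigl(\frac tT\Bigr)dt .
\]
The twisted fourth moment formula of Bettin, Bui, Li and
Radziwi\l\l~\cite[Theorem~1.1]{BBLR}, which extends that of Hughes and
Young~\cite{HY}, states in this case that
\begin{equation}\label{eqn:bblr}
J(\alpha)=\sum_\beta C(\beta)D(\beta)
\int\Bigl(\frac t{2\pi}\Bigr)^{\frac12\sum_j(\beta_j-\alpha_j)}
\Psi\Bigl(\frac tT\Bigr)dt+O(T^{19/20+\varepsilon}).
\end{equation}
The sum is over six vectors $\beta$: the vector $\alpha$, the vector
$(-\alpha_3,-\alpha_4,-\alpha_1,-\alpha_2)$, and the four obtained from
$\alpha$ by replacing one pair $(\alpha_i,\alpha_j)$, $i\le2<j$, by
$(-\alpha_j,-\alpha_i)$. The coefficients are
\begin{align*}
C(\beta)&=\frac{\prod_{i\le2<j}\zeta(1+\beta_i+\beta_j)}
{\zeta(2+\beta_1+\beta_2+\beta_3+\beta_4)},\\
D(\beta)&=\sum_{h,k}\frac{r(h)r(k)}{[h,k]}\,
B_1\Bigl(\frac h{(h,k)}\Bigr)B_2\Bigl(\frac k{(h,k)}\Bigr).
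\end{align*}
Here $B_1$ is the multiplicative function with
\[
B_1(p^e)=
\frac{\sum_{j\ge0}\sigma_{\beta_1,\beta_2}(p^j)\,\sigma_{\beta_3,\beta_4}(p^{j+e})\,p^{-j}}
{\sum_{j\ge0}\sigma_{\beta_1,\beta_2}(p^j)\,\sigma_{\beta_3,\beta_4}(p^{j})\,p^{-j}},
\qquad
\sigma_{a,b}(m)=\sum_{m_1m_2=m}m_1^{-a}m_2^{-b},
\]
and $B_2$ is obtained from $B_1$ by exchanging $(\beta_1,\beta_2)$ with
$(\beta_3,\beta_4)$.

We claim that $J(\alpha)\ll T$ when $|\alpha_j|\le10j/L$ for each $j$. By the
maximum principle we may suppose that $|\alpha_j|=10j/L$. Then
$|\beta_i+\beta_j|\ge10/L$ for $i\ne j$, so $C(\beta)\ll L^4$.

The denominator of $B_1(p^e)$ is the Euler factor of $C(\beta)$ at $p$, by
Ramanujan's identity, so it is bounded away from zero. Since
$|\beta_j|\le\frac1{100}$ for large $T$, it follows that
\[
B_1(p)=p^{-\beta_3}+p^{-\beta_4}+O(p^{-1/2}),\qquad B_1(p^2)\ll p^{1/2},
\]
and similarly for $B_2$. Apply \eqref{eqn:mellin} to the four factors
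$\lambda$ in $r(h)r(k)$, with variables $z_1,z_2$ for $h$ and $z_3,z_4$ for
$k$, and write $w_j=z_j+\eta$. The sum over $h$ and $k$ becomes an absolutely
convergent Euler product, with factors
\[
E_p=1+\sum_{i\le2<j}
\bigl(p^{-1-w_i-w_j}-p^{-1-w_i-\beta_j}-p^{-1-w_j-\beta_i}\bigr)+O(p^{-3/2}).
\]
We have $\Re(w_i+\beta_j)\ge9/L$ and $|w_i+\beta_j|\le2|z_i|$ for all $i,j$.
So \eqref{eqn:euler} bounds the product by $O(L^4|z_1z_2z_3z_4|^2)$, and
\eqref{eqn:kappa} gives $D(\beta)\ll L^{-4}$. This proves the claim.

In particular, for complex $a$ with $|a|\le10/L$, the choice
$\alpha=(a,a,\bar a,\bar a)$ gives
\begin{equation}\label{eqn:cont4}
\int_{9T/8}^{15T/8}|\zeta(\tfrac12+it+a)|^4\,|M(\tfrac12+\eta+it)|^4\,dt\ll T .
\end{equation}

It remains to pass to the points $t_n$. By Stirling's formula,
\begin{equation}\label{eqn:phase}
\vartheta(t_n+2z/L)=\vartheta(t_n)+z+O(1/L)\qquad(|z|\le3,\ T\le t_n\le 2T).
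\end{equation}
Hence $\|F_n\|\ll\max_{|a|\le6/L}|\zeta(s_n+a)|$. By Cauchy's formula and
H\"older's inequality, $\|F_n\|^4$ is at most a constant times the average of
$|\zeta(s_n+a)|^4$ over the circle $|a|=7/L$. Fix $a$ on that circle. The
function $|\zeta(s+a)M(s)|^4$ is subharmonic and the discs $|s-s_n|\le1/L$ are
disjoint. Therefore
\begin{multline*}
\sum_nW_n^2\,|\zeta(s_n+a)|^4\\
\ll L^2\int_{-1/L}^{1/L}\int_{9T/8}^{15T/8}
|\zeta(\tfrac12+\eta+it+a)\,M(\tfrac12+\eta+it)|^4\,dt\,d\eta,
\end{multline*}
which is $O(TL)$ by \eqref{eqn:cont4}.\qed

\subsection{Proof of \eqref{eqn:second}}
Now let $\alpha,\beta$ be complex numbers with $|\alpha|,|\beta|\le6/L$, and put
\[
H(s)=\zeta(s+\alpha)\zeta(1-s+\beta)M(s)M(1-s).
\]
We first show that sampling $H$ at the $s_n$ introduces no bias: for
$T\le T_1\le T_2\le2T$,
\begin{equation}\label{eqn:sampling}
\sum_{T_1<t_n\le T_2}H(s_n)
=\frac1\pi\int_{T_1}^{T_2}H(\tfrac12+it)\,\vartheta'(t)\,dt+O(T).
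\end{equation}
We use a contour integral of the type considered by Kalpokas and
Steuding~\cite{KS}.

Write $\zeta(s)=\chi(s)\zeta(1-s)$, so that
$\chi(\frac12+it)=e^{-2i\vartheta(t)}$, and let $X(s)=-e^{2i\varphi}\chi(s)$.
Then $X(s_n)=1$ and $X(\frac12+ig_n(\varphi))=-1$. We work in the region
$s=\sigma+it$ with $-\frac18\le\sigma\le\frac98$ and $T/2\le t\le3T$. There
\begin{equation}\label{eqn:stirling}
\begin{split}
\frac{\chi'}{\chi}(s)&=-\log\frac t{2\pi}+O(T^{-1}),\\
X(s)&=X(\tfrac12+it)\Bigl(\frac t{2\pi}\Bigr)^{1/2-\sigma}\bigl(1+O(T^{-1})\bigr).
\end{split}
\end{equation}
The first formula shows that $|X|$ strictly decreases with $\sigma$ and that
$X'\ne0$. So the zeros of $X-1$ in the region are exactly the $s_n$, and they
are simple. The convexity bound for $\zeta$ and the trivial bound for $M$ give
\begin{equation}\label{eqn:Hbound}
H(s)\ll T^{5/8+\varepsilon}y^{9/8}\ll T^{3/4}.
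\end{equation}

By \eqref{eqn:Hbound} we may move $T_1$ and $T_2$ to the nearest points
$g_n(\varphi)$, at a cost of $O(T^{3/4})$. The sum in \eqref{eqn:sampling} is
then
\[
\frac1{4\pi i}\oint\frac{\chi'}{\chi}(s)\,\frac{X(s)+1}{X(s)-1}\,H(s)\,ds,
\]
taken around the rectangle $-\frac18\le\sigma\le\frac98$, $T_1\le t\le T_2$.
On the horizontal sides $\Re X<0$, so $|X+1|\le|X-1|$ and the contribution is
$O(LT^{3/4})$. On the vertical sides
\[
\frac{X+1}{X-1}=
\begin{cases}
-1-2X+O(T^{-5/4}),&\sigma=\frac98,\\
\phantom{-}1+2X^{-1}+O(T^{-5/4}),&\sigma=-\frac18 .
\end{cases}
\]
The error terms contribute $O(LT^{1/2})$. For the terms $\mp1$ we move both
sides to the critical line, where $\chi'/\chi=-2\vartheta'$. They give the main
term of \eqref{eqn:sampling}, with an error $O(LT^{3/4})$.

The substitution $s\mapsto1-\bar s$ turns the term containing $X^{-1}$ into the
conjugate of the term containing $X$, with $(\alpha,\beta)$ replaced by
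$(\bar\beta,\bar\alpha)$. So \eqref{eqn:sampling} will follow from
\begin{equation}\label{eqn:alias}
\int_{T_1}^{T_2}\chi'(\tfrac98+it)\,H(\tfrac98+it)\,dt\ll T .
\end{equation}
Use $\zeta(1-s+\beta)=\zeta(s-\beta)/\chi(s-\beta)$ and \eqref{eqn:stirling}.
On $\sigma=\frac98$ this gives
\[
\chi'(s)H(s)=-\omega(t)\sum_{m\ge1}\frac{b(m)}{m^s}
\sum_{k\le y}\frac{\lambda(k)}{k^{1-s}}+O\bigl(Ly^{9/8}T^{-1}\bigr),
\]
where
\[
\omega(t)=\Bigl(\frac t{2\pi}\Bigr)^{-\beta}\log\frac t{2\pi},
\qquad
b(m)=\sum_{dm_1m_2=m}\lambda(d)\,m_1^{-\alpha}m_2^{\beta}.
\]
We have $\omega\ll L$, $\omega'\ll T^{-1}$ and $\sum|b(m)|m^{-9/8}\ll1$.
If $m\ne k$ then $|\log(k/m)|\gg1/k$, so integration by parts shows that these
terms contribute $O(Ly^{17/8})$ to \eqref{eqn:alias}. The terms $m=k$
contribute $O(TL|\Sigma|)$, where by \eqref{eqn:mellin}
\[
\Sigma=\sum_{k}\frac{\lambda(k)b(k)}{k}
=\iint\prod_p\Bigl(1+\frac{p^{-z_2}-p^{-\alpha}-p^{\beta}}{p^{1+z_1}}\Bigr)
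d\kappa(z_1)\,d\kappa(z_2).
\]
By \eqref{eqn:euler} the product is $O(L|z_1|^2)$, so $\Sigma\ll1/L$ by
\eqref{eqn:kappa}. This proves \eqref{eqn:alias}, and hence
\eqref{eqn:sampling}.

Partial summation in \eqref{eqn:sampling} now gives
\begin{equation}\label{eqn:smooth}
\sum_n\Phi(t_n/T)H(s_n)=\frac L{2\pi}\int w(t)H(\tfrac12+it)\,dt+O(T),
\end{equation}
where $w(t)=2\Phi(t/T)\vartheta'(t)/L$. The integral is Levinson's mollified
second moment, which we quote from Young~\cite[Lemma~3]{Y}. Suppose $w$ is
smooth and supported in $[T/4,2T]$, with $0\le w\le1$ and
$w^{(j)}\ll_j(L/T)^j$. Suppose the mollifier has coefficients
$\mu(k)P(\log(y/k)/\log y)$ for $k\le y=T^\theta$, where $0<\theta<\frac12$ and
$P$ is a real polynomial with $P(0)=0$ and $P(1)=1$. Then, uniformly for
bounded $a=\alpha L$ and $b=\beta L$,
\[
\int w(t)H(\tfrac12+it)\,dt=R(a,b)\int w(t)\,dt+O(T/L),
\]
where
\[
R(a,b)=1+\frac{1-e^{-a-b}}{\theta(a+b)}
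\int_0^1\bigl(P'(x)-\theta aP(x)\bigr)\bigl(P'(x)-\theta bP(x)\bigr)\,dx .
\]
Our $w$ satisfies these conditions, and $\frac L{2\pi}\int w=N+O(T)$. So
\eqref{eqn:smooth} equals $NR(a,b)+O(T)$. With $P(x)=x^3$ and
$\theta=\frac1{10}$ we find
\begin{equation}\label{eqn:R}
R(a,b)=\frac{1+e^{-a-b}}2+\frac{1-e^{-a-b}}{a+b}\Bigl(18+\frac{ab}{70}\Bigr).
\end{equation}

Take $a=2iu$ and $b=-2iv$. The functional equation gives
$Z(t)=e^{-i\vartheta(t)}\zeta(\frac12-it)$, so by \eqref{eqn:phase}
\[
W_nF_n(u)F_n(v)=e^{i(u-v)}\,\Phi(t_n/T)H(s_n)+O\bigl(L^{-1}W_n\|F_n\|^2\bigr).
\]
The errors sum to $O(T)$ by \eqref{eqn:sup}, and \eqref{eqn:R} shows that
$e^{i(u-v)}R(2iu,-2iv)=K(u,v)$. This proves \eqref{eqn:second}.\qed

\section{Zeros off the line and other forms of the law}\label{sec:other}

Gram's law is sometimes taken to include the requirement that no zero off the
critical line has its ordinate in the interval, as in \cite{Tr1}.
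Theorem~\ref{thm:shift} excludes such zeros only within distance $c/\log T$ of
the line, and we do not prove this stricter form unconditionally. It does
follow from much less than the Riemann hypothesis.

\begin{corollary}
Let $c$ be as in Theorem~\ref{thm:gram} and let $T$ be large. If at most
$cT\log T$ zeros of $\zeta$ with ordinate in $[T,2T]$ lie off the critical
line, then at least $\frac c2T\log T$ Gram intervals in $[T,2T]$ contain the
ordinate of exactly one zero of $\zeta$, counted with multiplicity.
\end{corollary}

\begin{proof}
Zeros off the line occur in pairs $\rho$, $1-\bar\rho$ with a common ordinate.
Each pair spoils at most one of the intervals given by Theorem~\ref{thm:gram}.
\end{proof}

Another form of the law asks that the $n$th zero lie in the $n$th interval.
There is no analogue of Theorem~\ref{thm:gram} for that form, since it holds
only for a set of $n$ of density zero; see \cite{K}.

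We have not computed the constant $c$. It depends on the implied constant in
\eqref{eqn:fourth}, and we expect the value given by this argument to be far
below the conjectured one.

\end{document}
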